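# A measure of linear independence for $1$, $\zeta(2)$, and $L(2,\chi_{-3})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the irrationality exponent of $L(2,\chi_{-3})$ is at most $11.5$. The previous bound, due to Calegari, Dimitrov and Tang, was $24781$. We also show that an integer linear form in $1,\zeta(2),L(2,\chi_{-3})$ of large height $H$ exceeds $H^{-89}$ in absolute value. Both results come from a determinant of double integrals.

## 1. Introduction

### 1.1. Approximations to Dirichlet $L$-values

Write
$$L=L(2,\chi_{-3})=\sum_{n\ge1}\frac{\chi_{-3}(n)}{n^2}=\frac{4}{3\sqrt3}\operatorname{Im}\operatorname{Li}_2(e^{\pi i/3}).$$
The irrationality of $\zeta(2)$ goes back to Legendre. That of $L$ was proved in 2024 by Calegari, Dimitrov and Tang, who showed that $1,\zeta(2),L$ are linearly independent over $\mathbf Q$ [CDT24, Theorem A]. They later bounded the irrationality exponent of $L$, and of each fixed nonzero rational combination of $L$ and $\pi^2$, by $24781$ [CDT25, §5.1]. We prove the following.

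**Theorem A.** *For all integers $p$ and all sufficiently large integers $q$,*
$$\left|L(2,\chi_{-3})-\frac pq\right|>\frac1{q^{11.5}}.$$

**Theorem B.** *For all $(r_0,r_1,r_2)\in\mathbf Z^3$ with $H=\max|r_i|$ sufficiently large,*
$$|r_0+r_1\zeta(2)+r_2L(2,\chi_{-3})|>H^{-89}.$$

Applied to the multiples of a hypothetical relation, Theorem B recovers [CDT24, Theorem A]. Fixing the ratio $r_1:r_2$ gives:

**Corollary C.** *Every nonzero rational linear combination of $\pi^2$ and $L(2,\chi_{-3})$ has irrationality exponent at most $90$. This includes the trigamma values $\psi_1(1/6)$, $\psi_1(1/3)$, $\psi_1(2/3)$ and $\psi_1(5/6)$.*

### 1.2. Comparisons to earlier work

The qualitative theorem of [CDT24] has been superseded by OpenAI's work on periods [OAI26b], whose accompanying formal development gives the algebraic independence of $\pi$ and $L$ (see [Xia26, Input 4.4]). We know of no approximation exponent derived from that work, and we do not use it. For $\zeta(2)$ alone, much smaller exponents than that of Corollary C are known [LBK26].

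Our proof uses no holonomy bounds. It belongs to the determinantal approach of Zudilin [Zud17], Brown [Bro26] and Fauzan [Fau26]. Its closest relative is OpenAI's proof that Catalan's constant is irrational [OAI26a]. From there we take the idea of pairing two families of polynomials against Beukers's kernel $1/(1-st)$ [Beu79], and of estimating the determinant through Cauchy's formula and logarithmic energy. The nonvanishing argument is of Shidlovsky type (compare [CDT24, §3.2]). Choosing contours where two branches of a harmonic function agree is an idea from Padé approximation [Nut84, GR87].

The new ingredients are the bilinear form of §2 and the test functions of §6.

### 1.3. An outline of the paper

In §2 we attach a matrix to the linear form. We find a large nonzero minor in §3, bound its denominator in §4, and bound its size in §§5–6. The theorems are proved in §7. Appendix A constructs a measure needed in §6.

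**Remark 1.1** (Notation). Put $\alpha=e^{\pi i/6}$, $\omega=e^{2\pi i/3}$ and $Q(s)=(s-\alpha)(s-\bar\alpha)$. The points $0,\alpha,\bar\alpha$ are at mutual distance $1$. We write $\mathbf D$ for the open unit disc, $\mathbf T$ for its boundary, $x^+=\max(x,0)$, and $\mathcal D(h)=\frac1{2\pi}\int|\nabla h|^2$. The symbol $x^\circ$ is the real number $\pi x/180$.

## 2. A bilinear form with a single period

Let $\Lambda=r_0+r_1\zeta(2)+r_2L$. We may assume $(r_1,r_2)\ne(0,0)$. Choose algebraic integers $c_{\xi\eta}=O(H)$, indexed by $\xi,\eta\in\{\alpha,\bar\alpha\}$, such that
$$c_{\xi\xi}=-2(\xi^2-\xi^{-2})r_2,\qquad c_{\alpha\bar\alpha}+c_{\bar\alpha\alpha}=9r_1,\qquad c_{\alpha\bar\alpha}c_{\bar\alpha\alpha}=12r_2^2.\tag{2.1}$$
This $2\times2$ matrix has rank one, so we may write $c_{\xi\eta}=c_\xi c'_\eta$. We treat two cases in parallel.

- **Case A.** Here $r_1=0$, and we take $c_{\xi\eta}=c_{\xi\xi}$. Thus $c_{\bar\alpha}=-c_\alpha$. Put $a=0$.
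- **Case B.** Here $(c_{\xi\eta})$ is any solution of (2.1). Put $a=1/8$.

In both cases put $K=5/4+a$, $a'=1/8$ and $K'=11/8$. For polynomials $f,g$, define
$$M(f,g)=\sum_{\xi,\eta}c_{\xi\eta}\int_0^\xi\!\!\int_0^\eta\frac{f(s)g(t)}{1-st}\,dt\,ds-9\Lambda\int_{\mathbf T}f(s)g(1/s)\,\frac{ds}{2\pi is}.\tag{2.2}$$
Write $M_{ij}=M(s^i,t^j)$ and $\gamma(m,n)=\sum c_{\xi\eta}\xi^m\eta^n$.

**Lemma 2.1.** *We have $M_{ii}=-9r_0-\sum_{m=1}^i\gamma(m,m)/m^2$. For $i\ne j$,*
$$M_{ij}=\frac1{j-i}\left(\sum_{m=1}^j\frac{\gamma(m+i-j,m)}m-\sum_{m=1}^i\frac{\gamma(m,m+j-i)}m\right).$$

*Proof.* The double integrals contribute $\sum_{n\ge1}\gamma(n+i,n+j)/((n+i)(n+j))$. The first formula follows from
$$\sum_{m\ge1}\frac{\gamma(m,m)}{m^2}=\sum c_{\xi\eta}\operatorname{Li}_2(\xi\eta)=9r_1\zeta(2)+9r_2L.$$
For the second, put $d=j-i$ and use partial fractions. Since $\sum_{m\ge1}\alpha^{\pm2m}/m=\pm\pi\sqrt{-1}/3$, the complete series cancels:
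$$\sum_{m\ge1}\frac{\gamma(m,m+d)-\gamma(m-d,m)}m=\frac{\pi\sqrt{-1}}3(\alpha^d-\alpha^{-d})(c_{\alpha\alpha}+c_{\bar\alpha\bar\alpha})=0.\qquad\square$$

For a large multiple $N$ of $8$, put
$$f_k=s^{aN+k}Q(s)^{N/8},\qquad g_l=t^{a'N+l}Q(t)^{N/8},\qquad \mathcal M=(M(f_k,g_l))_{0\le k,l<N}.$$
Then $\deg f_k<KN$ and $\deg g_l<K'N$.

**Lemma 2.2.** *Every Galois conjugate of a minor of $\mathcal M$ is, up to sign, the same minor for a solution of (2.1) with the same $r_i$, in the same case.*

*Proof.* An automorphism $\iota$ of $\overline{\mathbf Q}$ sends $\alpha$ to $e\alpha^{\pm1}$ with $e=\pm1$. The weights $\tilde c_{e\iota\xi,\,e\iota\eta}=\iota c_{\xi\eta}$ satisfy the same defining conditions. By Lemma 2.1, $\iota M_{ij}=e^{i+j}\tilde M_{ij}$. Also $(\iota Q)(s)=Q(es)$. So $\iota\mathcal M$ and $\tilde{\mathcal M}$ differ only in the signs of rows and columns. $\square$

## 3. Functional nonvanishing

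**Lemma 3.1.** *The rank of $\mathcal M$ is at least $N-4$.*

*Proof.* Let $f\neq0$ lie in the span of the $f_k$, with $M(f,g_l)=0$ for all $l$. It suffices to prove $\operatorname{ord}_0f\le aN+3$, because a kernel of dimension five would contain an element violating this.

Put $v(z)=z^{-K'N}Q(z)^{N/8}$, so that $g_l(1/z)/z=v(z)z^{N-1-l}$. Define
$$F(z)=\sum_\xi c_\xi\int_0^\xi\frac{f(s)\,ds}{z-s},\qquad \Psi(z)=\sum_\eta c'_\eta\int_{\bar\eta}^{\bar\eta\infty}\frac{F(x)v(x)\,dx}{z-x}-9\Lambda\,[fv]_-(z),$$
where $[fv]_-$ is the principal part at $0$. Substituting $t=1/x$ in (2.2) shows that, for $j<N$, the coefficient of $z^{-j-1}$ in the expansion of $\Psi$ at infinity is $M(f,g_{N-1-j})=0$.

The functions $fv,Fv,\Psi$ continue along all paths in $\mathbf C\smallsetminus\{0,\alpha,\bar\alpha\}$, with moderate growth. Continuation around a loop adds a multiple of $fv$ to $Fv$, and this multiple is nonzero for some loop. It adds a combination of $fv$ and $Fv$ to $\Psi$, and the coefficient of $Fv$ is nonzero for some loop. Hence the three functions are linearly independent, with unipotent monodromy. Their Wronskian is therefore a nonzero rational function.

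Up to powers of logarithms, their orders of vanishing are at least the following. At $0$ we replace $\Psi$ by $\Psi+9\Lambda fv$, which does not change the Wronskian.

| point | $fv$ | $Fv$ | $\Psi$ |
|---|---|---|---|
| $0$ | $\operatorname{ord}_0f-K'N$ | $-K'N$ | $0$ |
| $\alpha,\bar\alpha$ | $N/4$ | $N/8$ | $0$ |
| $\infty$ | $(K'-K-\frac14)N+1$ | $(K'-\frac14)N+1$ | $N+1$ |

The order of the Wronskian is at least the row sum minus $3$ at each finite point, and at least the row sum plus $3$ at infinity. It has no other poles. Summing gives $\operatorname{ord}_0f-(K-\frac54)N-3\le0$. $\square$

Fix a nonzero minor $\Delta$ of order $N-4$.

## 4. Denominator arithmetic

**Lemma 4.1.** *There are positive integers $d_N$, independent of the $r_i$, such that $d_N\Delta$ is an algebraic integer and $\log d_N\le(\tau+o(1))N^2$. Here $\tau=1405/768$ in Case A, and $\tau=273/128$ in Case B.*

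*Proof.* By Cauchy–Binet, $\Delta$ is a $\mathbf Z[\sqrt3]$-linear combination of minors of $(M_{ij})$ of order $N-4$, with $aN\le i<KN$ and $a'N\le j<K'N$. By Lemma 2.1, the primes $p\le\sqrt{K'N}$ contribute $O(N^{3/2}\log N)$ to $\log d_N$.

Let $p=xN>\sqrt{K'N}$ be prime, and let $e_{ij}\ge0$ be the least integer making $p^{e_{ij}}M_{ij}$ integral above $p$. Then $e_{ij}\le2$ always, $e_{ij}\le1$ unless $i\equiv j\bmod p$, and $e_{ij}=0$ if $i,j<p$. If $i\equiv j$ and $j<p\le i$, then $i\ge p+a'N$, and symmetrically. Therefore
$$e_{ij}\le 1_{i\ge p}+1_{i\ge p+a'N}+1_{j\ge p}+1_{j\ge p+aN}.\tag{4.1}$$
We sum this over the rows and columns of a minor. In Case B, the exponent of $p$ in $d_N$ can then be taken at most $N\nu(x)$, where
$$\nu(x)=\min\{2,\ 2(\tfrac{11}8-x)^++2(\tfrac54-x)^+\}.$$

In Case A we have $\gamma(0,p)=0$, so $e_{ij}\le1$ whenever $i<p$ and $j<2p$. Hence the last term of (4.1) may be replaced by $1_{j\ge2p}$, and also $e_{ij}\le1+1_{i\ge p}+1_{j\ge2p}$. This gives
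$$\nu(x)=\min\Big\{2,\ (\tfrac54-x)^++(\tfrac{11}8-2x)^++\min\{1,\ (\tfrac98-x)^++(\tfrac{11}8-x)^+\}\Big\}.$$
By the prime number theorem we may take $\tau=\int_0^\infty\nu(x)\,dx$, which has the stated values. $\square$

## 5. The archimedean bound

Let $h$ be a function with logarithmic singularities at some of $0,\alpha,\bar\alpha,\infty$. Its Dirichlet integral over $|s|<1/\rho$, with the discs of radius $\rho$ about $0,\alpha,\bar\alpha$ removed, has the form $c\log(1/\rho)+c'+o(1)$ in all cases below. We write $\mathcal D^*(h)=c'$.

**Definition 5.1.** A *test pair* for $a\in\{0,1/8\}$ consists of a Lipschitz function $m$ on $\overline{\mathbf D}$ vanishing on $\mathbf T$, and a function
$$u=a\log|s|+\tfrac18\log|Q|+P+C$$
on $\mathbf C$. Here $C$ is a constant, and $P$ is locally Lipschitz, harmonic for large $|s|$, and equal to $\log|s|+o(1)$ at infinity. The *energy* and *height* of the pair are
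$$\mathcal E=2C-\mathcal D^*(P)-\mathcal D(m),\qquad S=\max_{\mathbf T}u.$$
The pair is *$\varepsilon$-admissible* if $u\le m+\varepsilon$ along

- some path from $\bar\alpha$ to $\alpha$, when $a=0$;
- some paths from $0$ to $\alpha$ and from $0$ to $\bar\alpha$, when $a=1/8$.

The paths must be piecewise smooth and lie in $\mathbf D$, apart from the endpoints $\alpha,\bar\alpha$, which they approach nontangentially.

**Proposition 5.2.** *Fix $\varepsilon$-admissible test pairs $(u,m)$ for $a$ and $(u',m')$ for $a'$. If $|\Lambda|\le He^{-N(S+S')}$, then*
$$\log|\Delta|\le N\log H-\Big(\frac{\mathcal E+\mathcal E'}2-2\varepsilon\Big)N^2+O(N\log N),$$
*uniformly in the $r_i$. The same holds for every conjugate of $\Delta$.*

*Proof.* By Lemma 2.2 we need only treat $\Delta$. Move the integrals in (2.2) to the admissible paths. In Case A this is possible because the two $s$-integrals combine into one from $\bar\alpha$ to $\alpha$.

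Put $n=N-4$. Andréief's identity writes $\Delta$ as $1/n!$ times an integral of $\det(f_k(s_i))\det(g_l(t_i))$ over $n$ pairs $(s_i,t_i)$. Expand according to the two terms of (2.2). Consider a term in which the first $j$ pairs come from the double integral, while the others have $s_i\in\mathbf T$ and $t_i=1/s_i$. Since $c_{\xi\eta}=c_\xi c'_\eta$, we may symmetrize over $t_1,\dots,t_j$. This replaces the product of the kernels by $\mathcal C/j!$, where
$$\mathcal C=\det\big((1-s_it_{i'})^{-1}\big)_{i,i'\le j}.$$

For a compactly supported signed measure $\mu$ of finite energy, put $P_\mu=\int\log|\cdot-z|\,d\mu(z)$ and $I(\mu)=\int P_\mu\,d\mu$. Expanding $\mathcal D(P-P_\mu)\ge0$ and $\mathcal D(h+P_\mu)\ge0$ by Green's formula gives
$$I(\mu)\le2\int P\,d\mu+\mathcal D^*(P)\quad\text{if }\mu\text{ has mass }1,\tag{5.1}$$
$$I(\mu)\le-2\int h\,d\mu+\mathcal D(h)\quad\text{if }\mu\text{ has mass }0,\tag{5.2}$$
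for any Lipschitz function $h$ on the sphere.

*The polynomial determinants.* The determinant $\det(f_k(s_i))$ is the product of $\prod s_i^{aN}Q(s_i)^{N/8}$, a Vandermonde determinant, and a Schur polynomial whose parts are at most $4$. The last is a $4\times4$ determinant of elementary symmetric functions, so it is at most $e^{O(N)}$. Apply (5.1) to the average of the uniform probability measures on the circles of radius $1/N$ about the $s_i$. Subharmonicity gives
$$\log|\det(f_k(s_i))|\le N\sum_iu(s_i)-N^2\big(C-\tfrac12\mathcal D^*(P)\big)+O(N\log N).$$
The same argument applies to the $g_l$.

*The Cauchy determinant.* Put $y(s)=(1-s)/(1+s)$, $y_i=y(s_i)$ and $y_i'=-y(t_i)$. Then
$$|\mathcal C|=e^{O(N)}\,\frac{\prod_{i<i'}|y_i-y_{i'}||y'_i-y'_{i'}|}{\prod_{i,i'}|y_i-y'_{i'}|}.$$
Spread mass $1/N$ over the circle of radius $|\operatorname{Re}y_i|/N$ about each $y_i$, and likewise mass $-1/N$ about each $y_i'$. Circles of opposite signs lie in opposite half-planes. So averaging leaves the logarithm of the denominator unchanged, and does not decrease that of the numerator. Apply (5.2) with $h(y(s))=m(s)$ and $h(-y(t))=-m'(t)$. We obtain
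$$\log|\mathcal C|\le-N\sum_{i\le j}\big(m(s_i)+m'(t_i)\big)+\frac{N^2}2\big(\mathcal D(m)+\mathcal D(m')\big)-\frac12\sum_{i\le j}\log|\operatorname{Re}y_i\operatorname{Re}y'_i|+O(N\log N).$$

Now multiply the three bounds. The factors $|\operatorname{Re}y|^{-1/2}$ are integrable along the paths. Each pair with $i\le j$ contributes $O(He^{2\varepsilon N})$. Each remaining pair contributes $O(|\Lambda|e^{N(S+S')})=O(H)$. The constant terms add up to $-N^2(\mathcal E+\mathcal E')/2$. $\square$

## 6. Choosing the test functions and contours

**Proposition 6.1.** *Let $0<\varepsilon<1$, $a\in\{0,1/8\}$ and $K=5/4+a$. There is an $\varepsilon$-admissible test pair with*
$$\mathcal E\ge K^2A-\tfrac3{32}\log10,\qquad 0<S\le KB,$$
*where*

- *$(A,B)=(1.694,\ 2.342)$ if $a=0$;*
- *$(A,B)=(1.4197-0.1467\beta^2,\ 2.138-0.268\beta)$ for some $\beta\in[0,1]$, if $a=1/8$.*

The proof occupies this section.

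### 6.1. A triple cover

Introduce the variable $w$ by
$$w^3=\bar\alpha\,\frac{s-\alpha}{s-\bar\alpha}.$$
The sectors $0<\arg w<60^\circ$ and $120^\circ<\arg w<180^\circ$ each map conformally onto $\mathbf D$. The sector between them maps onto the exterior of $\mathbf D$. The points $\alpha,\bar\alpha$ correspond to $w=0,\infty$, and complex conjugation of $s$ corresponds to $w\mapsto1/\bar w$. On $|w|=1$, the point $s=\infty$ has argument $110^\circ$, and $s=0$ has arguments $10^\circ$ and $130^\circ$. The distance in $w$ to these points is asymptotic to $1/(3|s|)$ and $|s|/3$ respectively.

Let $G(w,\theta)$ be the Green function, with pole $e^{i\theta}$, of
$$\Pi=\{1/10<|w|<10,\ \operatorname{Im}w>0\},$$
extended by zero. Let $G^0$ be the Green function of the upper half-plane:
$$G^0(w,\theta)=\tfrac12\log(1+X_\theta),\qquad X_\theta=\frac{4\sin\theta\,\operatorname{Im}w}{|w-e^{i\theta}|^2}.\tag{6.1}$$
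We abbreviate an argument $w=e^{i\phi}$ to $\phi$. Put $\ell(x)=\log|2\sin(x/2)|$. Separation of variables gives
$$G^0(\phi,\theta)=\ell(\phi+\theta)-\ell(\phi-\theta),\qquad G(\phi,\theta)=G^0(\phi,\theta)-\sum_{k\ge1}\rho_k\sin k\phi\sin k\theta,\tag{6.2}$$
where $\rho_k=4/(k(100^k+1))$. Note that $\sum_{k\ge2}\rho_k<0.000202$.

If $a=0$, put $U=G(\cdot,110^\circ)$. If $a=1/8$, put
$$U=G(\cdot,110^\circ)-\tfrac1{11}G(\cdot,130^\circ)+\beta V,\qquad V=\int\big(G(\cdot,\theta)-G(\cdot,\theta+120^\circ)\big)\,d\sigma(\theta),$$
with $\sigma$ and $\beta$ chosen below. In both cases set
$$\Phi(w)=U(w)-U(\omega w)\quad\text{on}\quad\Sigma=\{1/10\le|w|\le10,\ 0\le\arg w\le60^\circ\}.$$

**Lemma 6.2.** *There is a positive measure $\sigma$ on $[10^\circ,29^\circ]$, with Hölder continuous density, mass $13/80$ and mean less than $15^\circ$, such that $\mathcal D(V)\le0.1467$ and, for $\beta=1$, we have $\Phi(\phi)\ge0$ on $[10^\circ,60^\circ]$.*

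This is proved in Appendix A. For $\beta=0$, formula (6.2) gives $\Phi(15^\circ)<-0.9$. By continuity we can fix $\beta\in[0,1]$ such that
$$\min_{10^\circ\le\phi\le60^\circ}\Phi(\phi)=-\varepsilon/3.\tag{6.3}$$

### 6.2. The test pair and its paths

If $\arg w\le120^\circ$ and $\theta\ge130^\circ$, then $G(w,\theta)\le G(w,110^\circ)$. This follows by reflecting the pole in the ray of argument $(\theta+110^\circ)/2\ge120^\circ$ and applying the minimum principle in the pole variable. Since $\frac1{11}+\frac{13}{80}<1$, we get $U>0$ on the part $\arg w\le120^\circ$ of $\Pi$.

Consequently $\Phi<0$ on the side $\arg w=0$ of $\Sigma$, and $\Phi>0$ on the side $\arg w=60^\circ$, corners excluded. Moreover $\Phi$ vanishes on the circular sides, is superharmonic inside $\Sigma$, and is invariant under $w\mapsto1/\bar w$.

Let $\Omega$ be the component of $\{\Phi>0\}$ containing the side $\arg w=60^\circ$. For $s\in\mathbf D$, take its preimage $w$ in the first sector and put
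$$(u_0,m_0)(s)=\begin{cases}(U(w),\,U(\omega w)),&w\in\Omega,\\ (U(\omega w),\,U(w)),&w\notin\Omega.\end{cases}$$
For $|s|\ge1$ put $u_0(s)=U(w)$, with $w$ in the middle sector. The definitions agree on the relative boundary of $\Omega$, where $\Phi=0$. By the signs on the radial sides, $u_0$ is continuous across $\mathbf T$ and $m_0$ vanishes there. Finally put
$$u=Ku_0-\tfrac38\big(\log^+(1/|10w|)+\log^+|w/10|\big),\qquad m=Km_0.$$

Let $Z\subset\Sigma$ be the compact set where $u_0-m_0\ge2\varepsilon/3$. Off $Z$ we have $u\le m+\varepsilon$. The set $Z$ avoids the circular sides and the relative boundary of $\Omega$. We use a standard fact of plane topology: if a compact subset of a closed quadrilateral contains no connected set meeting two opposite sides, then its complement contains a path joining the other two sides.

If $a=0$, one radial side lies in $\Omega$ and the other is disjoint from it. So a path avoiding $Z$ joins the two circular sides.

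Now let $a=1/8$. By (6.3), $\Phi(\phi_1)<0$ for some $\phi_1\in(10^\circ,60^\circ)$. By the minimum principle, a path in $\{\Phi<0\}$ joins $e^{i\phi_1}$ to the side $\arg w=0$. By symmetry we may take this path in $\Sigma'=\Sigma\cap\{|w|\le1\}$. It separates the arc $0\le\phi\le10^\circ$ from the side $\arg w=60^\circ$ in $\Sigma'$. Since $\Omega$ is symmetric, it misses this arc.

As $\Phi(10^\circ)=+\infty$, the set $\Omega$ also misses a neighbourhood of $e^{10^\circ i}$. Hence near $s=0$ the function $u$ has the required singularity $\frac K{11}\log|s|=a\log|s|$.

Remove from $\partial\Sigma'$ the side $|w|=1/10$ and a small arc about $\phi=10^\circ$. One of the two remaining arcs is disjoint from $\Omega$. On the other, every point of $Z$ lies in $\Omega$, by (6.3). So no connected subset of $Z\cap\Sigma'$ joins them, and a path avoiding $Z$ joins $e^{10^\circ i}$ to $|w|=1/10$. Its mirror image reaches $|w|=10$.

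In both cases we may take the paths piecewise smooth and away from the radial sides. We continue them radially to $w=0$ or $w=\infty$, through the region where $u\le0=m$. Thus $(u,m)$ is an $\varepsilon$-admissible test pair.

### 6.3. The energy

Write $u=a\log|s|+C_0+o(1)$ at $0$, and $u=\frac18\log|s-\xi|+C_1+o(1)$ at $\xi=\alpha,\bar\alpha$. Here $C_1=\frac38\log10$. Put $Y=KC-aC_0-\frac14C_1$. Because $0,\alpha,\bar\alpha$ are at mutual distance $1$, Green's formula gives
$$\mathcal D^*(u)=\mathcal D^*(P)-2a(C_0-C)-\tfrac12(C_1-C).$$
Hence $\mathcal E=2Y-\mathcal D^*(u)-\mathcal D(m)$.

Interchanging the two branches on $\Omega$ does not change the sum of the Dirichlet integrals. So we may compute this sum on the $w$-half-plane, where Green's formula gives
$$\mathcal D^*(u)+\mathcal D(m)=Y+K^2\beta\int\Phi\,d\sigma.$$
The last term is absent if $a=0$. For $a=1/8$, the symmetry of $G$ gives
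$$\int\Phi\,d\sigma=V(110^\circ)-\tfrac1{11}V(130^\circ)+\beta\,\mathcal D(V).$$
The two values of $V$ cancel against their contribution to $Y$. Reading off $C$ and $C_0$ from (6.2), we find $\mathcal E=K^2A^*-\frac3{32}\log10$. For $a=0$,
$$A^*=\log(6\sin110^\circ)-\sum_k\rho_k\sin^2(110^\circ k)>1.694.$$
For $a=1/8$,
$$\begin{aligned}A^*={}&\log(6\sin110^\circ)+\tfrac1{121}\log(6\sin130^\circ)-\tfrac2{11}\log\frac{\sin120^\circ}{\sin10^\circ}\\&-\sum_k\rho_k\big(\sin110^\circ k-\tfrac1{11}\sin130^\circ k\big)^2-\beta^2\mathcal D(V).\end{aligned}$$
The first line is $1.45000$ to five places, and the sum is below $0.03023$. This gives the stated bound.

### 6.4. The height

We must bound $U$ on the rays of arguments $60^\circ$ and $120^\circ$. For $a=0$, we have $U\le G^0(120^\circ,110^\circ)<2.342$ there.

For $a=1/8$, define $U^0$ like $U$, with $G^0$ in place of $G$. On $|w|=10^{\pm1}$, formula (6.1) gives $G^0(w,\theta)\le(11/9)^2G^0(w,110^\circ)$ for $\theta\ge130^\circ$. So $U^0\ge0$ there, and $U\le U^0$ on $\Pi$ by the maximum principle.

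On the ray $\arg w=60^\circ$, dropping the negative terms gives $U^0<1.1$.

On the ray $\arg w=120^\circ$, every $X_\theta$ is largest at $|w|=1$. For $\theta\ge130^\circ$, the ratio $X_\theta/X_{110^\circ}$ takes its minimum $q_\theta\le1$ at the same point. Replace $X_\theta$ by $q_\theta X_{110^\circ}$ in the negative terms of $U^0$. The resulting majorant increases with each remaining $X$, and it equals $U^0$ at $|w|=1$. Hence the maximum on this ray is
$$G^0(120^\circ,110^\circ)-\tfrac1{11}G^0(120^\circ,130^\circ)+\beta\int\big(\ell(\theta)+\ell(120^\circ+\theta)-2\ell(120^\circ-\theta)\big)\,d\sigma.$$
The first two terms total $2.13799\ldots$. The integrand is concave and increasing on $[10^\circ,29^\circ]$, and it equals $-1.652\ldots$ at $15^\circ$. By Jensen's inequality the integral is below $-0.268$. This completes the proof of Proposition 6.1. $\square$

## 7. Proofs of Theorems A and B

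Put $\kappa=11.5$ in Case A and $\kappa=90$ in Case B. Take $\varepsilon=10^{-4}$ and the test pairs of Proposition 6.1.

For $a=1/8$, our lower bound for $\mathcal E/2-S/\kappa$ is concave in $\beta$ and larger at $\beta=0$ than at $\beta=1$. So we may evaluate it at $\beta=1$. This gives
$$\frac{\mathcal E}2-\frac S\kappa\ge\begin{cases}2.4309/2-2.9275/\kappa,&a=0,\\ 2.1908/2-2.5713/\kappa,&a=1/8.\end{cases}$$
Put $\delta=\frac12(\mathcal E+\mathcal E')-(S+S')/\kappa-\tau$. Then
$$\delta\ge\begin{cases}2.31085-0.47816-1.82943>0.003&\text{in Case A},\\ 2.19080-0.05714-2.13282>0.0008&\text{in Case B}.\end{cases}$$

Suppose that $|\Lambda|\le H^{1-\kappa}$. Let $N$ be the largest multiple of $8$ with $N(S+S')\le\kappa\log H$. Then Proposition 5.2 applies. Together with Lemma 4.1, it bounds every conjugate of the nonzero algebraic integer $d_N\Delta$ by
$$\exp\big(-(\delta-2\varepsilon+o(1))N^2\big).$$
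This is less than $1$ for large $H$, which is impossible. Hence $|\Lambda|>H^{1-\kappa}$ for all large $H$.

Case B is Theorem B. For Theorem A we may assume $|p|\le q$, and we apply Case A to $(r_0,r_2)=(-p,q)$. $\square$

## 8. Complements and further questions

One expects that the exponents $11.5$ and $89$ can both be replaced by $2+\varepsilon$, which would be optimal by Dirichlet's theorem. We have not proved this. Our parameters were chosen so that a single measure $\sigma$ serves both theorems, and they are not fully optimized.

The cancellation in Lemma 2.1 uses $|1-e^{\pi i/3}|=1$. With $e^{\pi i/2}$ in place of $e^{\pi i/3}$, a multiple of $\log2$ survives. The construction therefore does not transfer directly to Catalan's constant.

## Appendix A. Choosing a measure

We prove Lemma 6.2. Throughout, $\beta=1$.

### A.1. The measure

We use a Wachter law [Wac80]. Put
$$\mu=\tfrac{13}{80},\qquad a_0=\tfrac1{11},\qquad e_0=\tfrac{13}{10},\qquad b_0=e_0+a_0+2\mu=\tfrac{151}{88}.$$
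Define $y_0\approx0.167328$ and $y_1\approx18.265801$ by
$$\sqrt{y_0y_1}=25a_0/e_0,\qquad\sqrt{(y_0+25)(y_1+25)}=25b_0/e_0.$$
With $\theta=(10+y)^\circ$, let
$$d\sigma=\frac{e_0\sqrt{(y-y_0)(y_1-y)}}{2\pi y(y+25)}\,dy\quad\text{on }[y_0,y_1].$$
Comparing jumps and residues gives
$$2\int\frac{d\sigma}{x-y}=\frac{b_0}{x+25}-\frac{a_0}x-\frac{e_0\sqrt{(x-y_0)(x-y_1)}}{x(x+25)},$$
with the root asymptotic to $x$. So $\sigma$ has mass $\mu$. Integrating, we get a constant $c_0$ such that
$$-2\int\log|x-y|\,d\sigma\ge c_0+a_0\log x-b_0\log(x+25)\qquad(x>0),\tag{A.1}$$
with equality on $[y_0,y_1]$.

Write $y=\frac12(y_0+y_1)+2r\cos\vartheta$, where $r=(y_1-y_0)/4\approx4.524618$. For $j=0,1$ we have $y+25j=(r/z_j)|1+z_je^{i\vartheta}|^2$, with $z_0\approx0.825298$ and $z_1\approx0.134632$. Partial fractions express $\sigma$ through Poisson kernels, and give
$$2\int\cos k\vartheta\,d\sigma=b_0(-z_1)^k-a_0(-z_0)^k\qquad(k\ge1).$$
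Consequently $\theta$ has mean $\bar\theta\approx14.87325^\circ$ and variance below $0.005544$, and
$$c_0=e_0\log r-b_0\log z_1+a_0\log z_0\approx5.38570,$$
$$\int\log(y+25j)\,d\sigma=\mu\log(r/z_j)+b_0\log(1-z_jz_1)-a_0\log(1-z_jz_0).$$
The last integral is approximately $0.178299$ for $j=0$ and $0.550467$ for $j=1$. Integrating (A.1) against $\sigma$ and converting to radians gives
$$-2\iint\log|\theta-\theta'|\,d\sigma\,d\sigma<0.16065.\tag{A.2}$$

### A.2. The Dirichlet integral

Write $\ell(x)=\log|x|-h(x)$. On $|x|\le90^\circ$ we have $h\ge0$ and $\frac1{12}\le h''\le0.1$. Put
$$J_0(x)=\log(1+2\cos x)+2h(x),\qquad J(x)=\ell(x)+\ell(120^\circ-x)-2\ell(120^\circ+x).$$
With $G^0$ in place of $G$, the difference $V(\phi)-V(\phi+120^\circ)$ is the $\sigma$-integral of
$$k(\phi,\theta)=-2\log|\phi-\theta|+J_0(\phi-\theta)+J(\phi+\theta).$$
The series subtracted in (6.2) is a positive semidefinite kernel, so $\mathcal D(V)\le\iint k\,d\sigma\,d\sigma$.

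The function $J_0$ is even, and $-0.85\le J_0''\le-0.4$ on $|x|\le50^\circ$. The function $J$ is concave on $[20^\circ,58^\circ]$ and increasing up to $30^\circ$. So (A.2) and Jensen's inequality give
$$\mathcal D(V)\le0.16065+\mu^2\big(\log3+J(30^\circ)\big)<0.16065-0.014<0.1467.$$

### A.3. Positivity on the arc

Put
$$T(\phi)=\ell(\phi+10^\circ)+\ell(\phi+110^\circ)-\tfrac{10}{11}\big(\ell(110^\circ-\phi)+\ell(130^\circ-\phi)\big)-\tfrac1{11}\ell(\phi+130^\circ).$$
By (6.2),
$$\Phi(\phi)=T(\phi)-a_0\ell(\phi-10^\circ)+\int k(\phi,\theta)\,d\sigma+\sum_{n\ge1}\rho_n\lambda_n\big(\sin n(\phi+120^\circ)-\sin n\phi\big),$$
where $|\lambda_n|\le1+a_0+2\mu$ and
$$\lambda_1=\sin110^\circ-a_0\sin130^\circ-\sqrt3\int\cos(\theta+60^\circ)\,d\sigma.$$
Taylor's formula at $\bar\theta$ gives $0.7965<\lambda_1<0.797$. Hence the series is at least $0.0547\cos(\phi+60^\circ)-0.0006$. Also
$$c_0-b_0\log25+(2\mu+a_0)\log(180/\pi)>1.5460.$$
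By (A.1) and $h\ge0$, we therefore have $\Phi\ge R$ on $[10^\circ,60^\circ]$, where
$$R(\phi)=T(\phi)+\int\big(J_0(\phi-\theta)+J(\phi+\theta)\big)d\sigma+0.0547\cos(\phi+60^\circ)-b_0\log\frac{\phi+15^\circ}{25^\circ}+1.5454.$$
It remains to show that $R(10^\circ)>0$ and that $R$ is increasing.

Put $J_1(x)=J(x)-\log x$. Since $\ell''(x)=-1/(4\sin^2(x/2))$, we have
$$J_1''(x)\ge0.4+\ell''(120^\circ-x)\qquad(0<x\le90^\circ).\tag{A.3}$$
In particular $J_1''\ge-0.2$ for $x\le39^\circ$.

*The value at $10^\circ$.* At $\phi=10^\circ$, the integrand in $R$ exceeds $-0.6470$ at $\theta=\bar\theta$. Its second derivative in $\theta$ is at least $-0.85-0.2-(20^\circ)^{-2}>-9.3$. So the integral exceeds $\mu(-0.6470-4.65\cdot0.005544)>-0.1094$. Since $T(10^\circ)>-1.4529$,
$$R(10^\circ)>-1.4529-0.1094+0.0187+1.5454>0.$$

*The derivative.* Define $q$ by
$$R'(\phi)=\frac1{\phi+10^\circ}+\int\frac{d\sigma}{\phi+\theta}-\frac{b_0}{\phi+15^\circ}+q(\phi).$$
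The function $J_0'(-x)+J_1'(20^\circ+x)$ is increasing on $[0,19^\circ]$, so it is at least $J_1'(20^\circ)>-0.8127$. Also $T'(10^\circ)-1/20^\circ>0.8868$. Therefore
$$q(10^\circ)>0.8868-0.8127\mu-0.0515>0.7.$$

Next put $W=-\ell''(110^\circ-\phi)\ge0.426$. Termwise,
$$T''(\phi)+(\phi+10^\circ)^{-2}\ge-0.1-\tfrac13+\tfrac{10}{11}\big(W+\tfrac13\big)+\tfrac1{44}.$$
For $\theta\le29^\circ$ and $\phi\le60^\circ$, we have
$$-\ell''(120^\circ-\phi-\theta)\le(\sin25^\circ/\sin15.5^\circ)^2\,W<2.51W.$$
Combining these with (A.3) gives
$$q'\ge\big(\tfrac{10}{11}W-0.108\big)-\mu(0.45+2.51W)-0.019>0.5W-0.201>0.$$
Thus $q>0.7$ throughout.

Finally put $z=\phi+10^\circ$ and $d=5^\circ$. Jensen's inequality gives $\int d\sigma/(\phi+\theta)\ge\mu/(z+d)$. Hence
$$(z+d)R'\ge\frac dz+0.7(z+d)+1+\mu-b_0\ge2\sqrt{0.7d}+0.7d-0.5535>0,$$
because $2\sqrt{0.7d}+0.7d>0.555$. This proves Lemma 6.2. $\square$
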